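# The local embedding problem below p = 2: sharp growth rates and the zeros of Dirichlet series in ℋᵖ

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $0<p<2$ we show that the best constant in the local embedding inequality for Dirichlet polynomials of length $N$ is $\exp\big(\Theta((2-p)^{2/3}(\log\log N)^{1/3})\big)$. Earlier lower bounds were powers of $\log\log N$, and earlier upper bounds were powers of $\log N$. We deduce a sharp answer to a problem of Saksman and Seip on zero sets. For functions in $\mathscr H^p$, local Blaschke sums truncated at distance $\delta$ from the critical line are $O((\log 1/\delta)^{1/3})$, and this rate is attained.

## 1. Introduction

The letter $q$ always denotes a prime. Let $z_q$ be independent random variables, uniform on the unit circle, and let $z(m)$ be their completely multiplicative extension. The Bohr lift of a Dirichlet polynomial $f(s)=\sum a_mm^{-s}$ is $F(z)=\sum a_mz(m)$. We denote Bohr lifts by the corresponding capital letters.

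The space $\mathscr H^p$ is the completion of the Dirichlet polynomials under $\|f\|_p=(\mathbb E|F|^p)^{1/p}$. This (quasi-)norm is invariant under vertical translation. The elements of $\mathscr H^p$ are Dirichlet series converging for $\sigma=\operatorname{Re}s>1/2$, and they satisfy (see [2, 4])
$$|f(s)|^p\le\zeta(2\sigma)\|f\|_p^p.\tag{1}$$

Their behaviour near the critical line is measured by
$$\Lambda_p(N)=\sup\Big\{\int_0^1|f(\tfrac12+it)|^pdt:\ f=\sum_{m\le N}a_mm^{-s},\ \|f\|_p\le1\Big\},$$
$$M_p(\delta)=\sup\Big\{\int_0^1|f(\tfrac12+\delta+it)|^pdt:\ f\in\mathscr H^p,\ \|f\|_p\le1\Big\}.$$

### Previous results

Both quantities are bounded for $p=2$, by Hedenmalm, Lindqvist and Seip [10], and for all $p>2$, by the recent theorem of Chen, Fang, Guo, Hou, Shao and Zhou [5]. For $0<p<2$, the best results I know are the following.

* **Lower bounds.** Harper's theorem on random multiplicative functions [9] gives $\Lambda_p(N)\gg_p(\log\log N)^{p/4}$. Hamdan's estimates for divisor twists [8] likewise save powers of $\log\log N$.
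* **Upper bounds.** Point evaluation gives $\Lambda_p(N)\ll\log N$ and $M_p(\delta)\ll1/\delta$. For $1\le p<2$, the Bergman embedding of Bayart and Brevig [3] lowers the exponent, giving $M_p(\delta)\ll_p\delta^{-(1-p/2)}$.
* **Function theory.** Saksman and Seip [12, Problems 2.2–2.4] asked for the Carleson measures of $\mathscr H^p$, whether its zero sets satisfy the Blaschke condition, and whether its elements are locally in the Nevanlinna class. Allu and Mondal [1] answered the last question negatively, without a rate. Perfekt [11] proved that length measure on a horizontal segment is a Carleson measure for $\mathscr H^1$.

### New results

**Theorem 1.** There are absolute constants $c_1,C_1>0$ such that, for every $0<p<2$, all $N\ge N_0(p)$ and all $0<\delta\le\delta_0(p)$,
$$c_1\le\frac{\log\Lambda_p(N)}{(2-p)^{2/3}(\log\log N)^{1/3}}\le C_1,\qquad c_1\le\frac{\log M_p(\delta)}{(2-p)^{2/3}(\log1/\delta)^{1/3}}\le C_1.$$

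Let $\beta+i\gamma$ run over the zeros of $f$, with multiplicity. For a bounded interval $I$ put
$$B_f(I,\delta)=\sum_{\gamma\in I,\ \beta>1/2+\delta}(\beta-\tfrac12),\qquad T_f(I,\delta)=\int_I\log^+|f(\tfrac12+\delta+it)|\,dt.$$

**Theorem 2.** Let $0<p<2$.

(a) For every nonzero $f\in\mathscr H^p$ and every bounded $I$, both $B_f(I,\delta)$ and $T_f(I,\delta)$ are $O((\log1/\delta)^{1/3})$ as $\delta\to0$.

(b) There is a nonzero $f\in\mathscr H^p$ such that, for every nondegenerate interval $I\subset[0,1]$,
$$B_f(I,\delta)\asymp T_f(I,\delta)\asymp(\log1/\delta)^{1/3}\qquad(\delta\to0).$$

(c) The series $\sum_{0\le\gamma\le1}(\beta-\frac12)\big(\log(2+\frac1{\beta-1/2})\big)^{-a}$ converges for every nonzero $f\in\mathscr H^p$ if and only if $a>1/3$.

This settles Problem 2.3 of [12] in sharp form. The mere failure of the Blaschke condition can also be extracted from the example in [1], using Lemma 6 below. The rate is new in both directions.

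Call a measure $\mu$ on $\{\sigma>1/2\}$ a *Carleson measure* for $\mathscr H^p$ if $\int|f|^pd\mu\ll\|f\|_p^p$ on $\mathscr H^p$. Put
$$R(I,n)=\{\sigma+it:\ 0<\sigma-\tfrac12\le e^{-n}|I|,\ t\in I\}.$$

**Theorem 3.** There is an absolute $c_0>0$ such that the following holds for $0<p<2$ and every finite measure $\mu$ with bounded support. Implied constants may depend on $\mu$ and $p$.

(a) If $\mu$ is a Carleson measure for $\mathscr H^p$, then for $|I|\le1$ and $n\ge n_0(p)$,
$$\mu(R(I,n))\ll|I|\exp\big(-c_0(2-p)^{2/3}n^{1/3}\big).$$

(b) Conversely, $\mu$ is a Carleson measure for $\mathscr H^p$ if, for $|I|\le 1$,
$$\mu(R(I,0))\ll|I|\exp\big(-2C_1(2-p)^{2/3}(\log1/|I|)^{1/3}\big).$$

For measures $d\nu(\sigma)\,dt$ on a rectangle, the two conditions differ only in the absolute constant in the exponent. In particular, $\mathscr H^p$ embeds locally in the $L^p$ Bergman space with weight $(\sigma-\frac12)^\alpha$ for every $\alpha>-1$. I do not obtain a full characterization of Carleson measures, nor the existence of limits for the ratios in Theorem 1.

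### Sources of the method

The lower bounds start from the method of Chen, Guo and Wang [6]. They use Khintchine's inequality and Fubini's theorem to turn the $\mathscr H^p$ norm of a random series into a square function, and they test inclusions on finite Euler products with fractional exponents. We combine these two devices. We randomize a family of Euler-type products whose exponent decreases linearly in $\log\log q$.

The upper bounds use Perfekt's observation [11] that a reproducing kernel can be restricted to the Möbius image of a rotation-invariant set. His sets have measure at least $1/2$ and bounded overlap. Ours have small measure, and we control their overlap by a second moment.

Tilted measures are used as in [9]. The exponent $1/3$ comes from the same small-deviation balance as in the consistent minimal displacement of branching random walks [7].

## 2. Prime sums

In Sections 2–4, constants are absolute unless a dependence is indicated. Put $y_k=\exp(e^k)$. The prime number theorem gives
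$$\sum_{q\le e^u}\frac1q=\log u+\text{const}+\mathcal E(u),\qquad \mathcal E(u)\ll u^{-2}\quad(u\ge1).$$
We use the standard estimates
$$\sum_{y_j<q\le y_k}\frac1q=k-j+O(1),\qquad\sum_{q\le y}\frac{\log q}q\ll\log y,\qquad\sum_{e^u\le q\le e^{u+1}}\frac1q\ll\frac1u.\tag2$$
The last of these implies $\sum_{q>\exp(1/\delta)}q^{-1-2\delta}\ll1$ for $0<\delta\le1$. We also need
$$\sum_{y<q\le x}q^{-1-2\delta-ih}\ll1\qquad(\delta\ge0,\ \ 0<|h|\le1,\ \ \log y\ge1/|h|).\tag3$$
For $\delta=0$ this sum equals $\int e^{-ihu}\,du/u+\int e^{-ihu}\,d\mathcal E(u)$, taken over $(\log y,\log x]$. Both integrals are $O(1)$ after integration by parts. Abel summation then inserts the decreasing weight $q^{-2\delta}$.

## 3. The lower bounds

### Randomization

Let $(f_\tau)$ be a finite family in $\mathscr H^p$. Put $g=\sum\xi_\tau f_\tau$, where the $\xi_\tau$ are independent standard complex Gaussians. By Fubini's theorem,
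$$\mathbb E_\xi\|g\|_p^p=\Gamma(1+\tfrac p2)\,\mathbb E\Big(\sum|F_\tau|^2\Big)^{p/2},\qquad\mathbb E_\xi|g(s)|^p=\Gamma(1+\tfrac p2)\Big(\sum|f_\tau(s)|^2\Big)^{p/2}.\tag4$$
Hence, if $\int|f|^pd\mu\le K\|f\|_p^p$ on the span of the family, then
$$\int\Big(\sum|f_\tau|^2\Big)^{p/2}d\mu\le K\,\mathbb E\Big(\sum|F_\tau|^2\Big)^{p/2}.\tag5$$

### The test functions

Write $\omega(n)=c_0(2-p)^{2/3}n^{1/3}$, where $c_0>0$ is a sufficiently small absolute constant.

**Proposition 4.** Let $0<p<2$, let $j\ge0$ and $n\ge n_0(p)$ be integers, and let $I$ be an interval of length $e^{-j}$. There is a finite family $(f_\tau)$ in $\mathscr H^p$ such that
$$\max_\tau|f_\tau(s)|\gg_p1\quad\text{on }\overline{R(I,n)},\tag6$$
$$\mathbb E\Big(\sum_\tau|F_\tau|^2\Big)^{p/2}\le|I|\,e^{-\omega(n)}.\tag7$$

*Proof.* By translation we may take $I=[0,e^{-j}]$. Let $\mathcal T=I\cap e^{-j-n}\mathbb Z$, so that $|\mathcal T|\le2e^n$. For $1\le k\le n$ put
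$$W_k(t)=\sum_{y_j<q\le y_{j+k}}\big(z_qq^{-1/2+it}-q^{-1}\big),\qquad W_{\rm av}(t)=\frac1n\sum_{k=1}^nW_k(t).$$
Let $X_k$ and $X_{\rm av}$ be their real parts. Put $\lambda=2/p-1$. For $\tau\in\mathcal T$ define $F_\tau=\Phi\, G_\tau$, where
$$\Phi=\exp\Big(\frac2p\sum_{q\le y_j}(z_qq^{-1/2}-q^{-1})\Big),\qquad G_\tau=\begin{cases}\exp\big(W_n(\tau)+\lambda W_{\rm av}(\tau)\big),&1\le p<2,\\ \exp\big((W_n(\tau)+W_{\rm av}(\tau))/p\big),&0<p<1.\end{cases}$$
Each $F_\tau$ is an entire function of finitely many variables, so it is the lift of some $f_\tau\in\mathscr H^p$.

*Step 1: proof of (6).* Let $s=\frac12+\delta+it\in\overline{R(I,n)}$, and choose $\tau\in\mathcal T$ with $|t-\tau|\le e^{-j-n}$. At the point $z_q=q^{-s}$, (2) gives
$$|W_k(\tau)|\le\sum_{q\le y_{j+n}}\frac{|q^{-\delta-i(t-\tau)}-1|}q\le2e^{-j-n}\sum_{q\le y_{j+n}}\frac{\log q}q\ll1.$$
Since $|\delta+it|\le2e^{-j}$, the exponent of $\Phi$ is $O(1/p)$ in the same way. This proves (6).

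*Step 2: reductions.* For real $r$ we have $\mathbb E|e^{rz_q}|^2=\sum_\nu r^{2\nu}/\nu!^2\le e^{r^2}$. Hence
$$\mathbb E|\Phi|^p\ll e^{-j},\qquad\mathbb Ee^{2X_k(t)}\ll e^{-k}.\tag8$$
The factor $\Phi$ is independent of $S=\sum_\tau|G_\tau|^2$. It therefore suffices to prove, for $n\ge n_0(p)$, that
$$\mathbb ES^{p/2}\ll n^{1/2}\exp\big(-c(2-p)^{2/3}n^{1/3}\big).\tag9$$
For $p<1$, the inequality $(\sum u_\tau^{1/p})^p\le\sum u_\tau$ for $u_\tau\geq0$ reduces (9) to the case $p=1$. So assume $1\le p<2$, which gives $0<\lambda\le1$.

Put
$$X^*=\max_{\tau\in\mathcal T}\max_{k\le n}X_k(\tau),\qquad D(t)=\max_{k\le n}X_k(t)-X_{\rm av}(t).$$
Then $S\le e^{2\lambda X^*}\sum_\tau e^{2X_n(\tau)-2\lambda D(\tau)}$. Since $\lambda p/2=1-p/2$, Hölder's inequality gives
$$\mathbb ES^{p/2}\le\big(\mathbb Ee^{2X^*}\big)^{1-p/2}\Big(\sum_\tau\mathbb Ee^{2X_n(\tau)-2\lambda D(\tau)}\Big)^{p/2}.\tag{10}$$

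*Step 3: the first factor.* Fix $k$, and put $y=y_{j+k}$ and $v=\sum_{y_j<q\le y}1/q=k+O(1)$. Expand
$$h(t):=e^{W_k(t)}=e^{-v}\sum_mb_mm^{it}z(m).$$
Here $b$ is multiplicative, with $b_{q^\nu}=q^{-\nu/2}/\nu!$ for the primes $y_j<q\le y$. For these primes $q^{1/\log y}\le1+2\log q/\log y$. So by (2),
$$\sum_mb_m^2m^{1/\log y}\le\exp\Big(\sum_{y_j<q\le y}q^{-1+1/\log y}\Big)\ll e^v.$$
Since $(\log m)^2\le2(\log y)^2m^{1/\log y}$, we obtain $\mathbb E|h'(t)|^2\ll e^{2(j+k)}e^{-k}$. Now
$$\sup_I|h|^2\le\frac1{|I|}\int_I|h|^2+2\int_I|h||h'|.$$
By (8) and Cauchy–Schwarz, $\mathbb E\sup_I|h|^2\ll e^{-k}+e^{-j}e^{j+k}e^{-k}\ll1$. Summing over $k$ gives
$$\mathbb Ee^{2X^*}\ll n.\tag{11}$$

*Step 4: the second factor.* By rotation invariance, all terms of the sum in (10) equal the term with $\tau=0$. We drop the argument $\tau$. Let $\widetilde{\mathbb P}$ be the probability measure with density proportional to $e^{2X_n}$. By (8), the sum is $\ll\widetilde{\mathbb E}e^{-2\lambda D}$.

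Under $\widetilde{\mathbb P}$ the $z_q$ remain independent, with densities proportional to $\exp(2q^{-1/2}\operatorname{Re}z_q)$. These densities are bounded below by an absolute constant, so each $\operatorname{Re}z_q$ has variance $\gg1$.

Let $\ell=\lceil(n/\lambda)^{2/3}\rceil$. Consider an increment $Y=X_{k+\ell}-X_k$ and an independent copy $Y'$. Then $Y-Y'$ is a sum of independent symmetric variables bounded by $2$. Its variance $V$ satisfies $V\gg\ell$ by (2), and its fourth moment is at most $3V^2+4V\le7V^2$ for large $n$. The Paley–Zygmund inequality gives $\widetilde{\mathbb P}(|Y-Y'|\ge\sqrt V/2)\gg1$, and hence $\widetilde{\mathbb P}(|Y|\ge\sqrt V/4)\gg1$. Since $\lambda\ell^{3/2}/n\ge1$, there is an absolute $c>0$ with
$$\widetilde{\mathbb E}\exp(-2\lambda\ell|Y|/n)\le e^{-c}.\tag{12}$$

Put $J=\lfloor n/(2\ell)\rfloor$. For $1\le a\le\ell$ and $0\le b<J$, let
$$Y_{a,b}=X_{a+(2b+1)\ell}-X_{a+2b\ell}.$$
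The $2\ell J$ indices occurring here are distinct and lie in $[1,n]$. For any $k,k'$ we have
$$|X_k-X_{k'}|\le(\max_iX_i-X_k)+(\max_iX_i-X_{k'}).$$
It follows that
$$D\ge\frac1\ell\sum_{a=1}^\ell\ \frac\ell n\sum_{b<J}|Y_{a,b}|.$$
For fixed $a$ the variables $Y_{a,b}$ are independent. Convexity of the exponential and (12) therefore give $\widetilde{\mathbb E}e^{-2\lambda D}\le e^{-cJ}$.

For $n\ge n_0(p)$ we have $J\gg(\lambda^2n)^{1/3}\gg(2-p)^{2/3}n^{1/3}$. Together with (10) and (11), this proves (9). ∎

### Proof of the lower bounds in Theorem 1

Take $I=[0,1]$. For $M_p(\delta)$, let $n=\lfloor\log1/\delta\rfloor$ and apply (5) to length measure on $\frac12+\delta+iI$. By (6) and (7), $M_p(\delta)\gg_pe^{\omega(n)}$.

For $\Lambda_p(N)$, let $n=\lfloor\frac12\log\log N\rfloor$ and $\eta=e^{-n}$. Each $f_\tau=\sum c_mm^{-s}$ is a constant in $(0,1]$ times
$$\exp\Big(\sum_{q\le y_n}\alpha_qq^{-1/2-s}\Big),\qquad|\alpha_q|\le2/p.$$
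Since $q^\eta\le e$ for $q\le y_n$, both $\sum|c_m|m^{-1/2+\eta}$ and $\sum|c_m|^2m^{2\eta}$ are at most $e^{O_p(n)}$. Also $N^{-\eta}\le\exp(-e^n)$.

The tail $\sum_{m>N}c_mm^{-s}$ is therefore at most $\exp(-e^n+O_p(n))$, both uniformly on $\sigma\ge1/2$ and in $\mathscr H^2$ norm. There are at most $2e^n$ functions $f_\tau$. So for large $n$ their truncations to $m\le N$ still satisfy (6), and they satisfy (7) up to an absolute factor. Applying (5) on $\frac12+iI$ gives $\Lambda_p(N)\gg_pe^{\omega(n)}$.

In both cases the constants depending on $p$ are absorbed once $n$ is large. ∎

## 4. The upper bounds

We treat the two quantities together.

* For $\Lambda_p(N)$, put $\delta=0$, $x=N$ and $n=\lceil\log\log N\rceil$.
* For $M_p(\delta)$, put $n=\lceil\log1/\delta\rceil$ and let $x$ be arbitrary. By (1), it suffices to consider Dirichlet polynomials.

In this section all primes are at most $x$, and $f$ is a Dirichlet polynomial in these primes. Put $r_q=q^{-1/2-\delta}$ and $a_q(t)=r_qq^{-it}$, so that $f(\frac12+\delta+it)=F(a(t))$. In both cases
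$$\sum_{q>y_n}r_q^2\ll1,\qquad\sum_qr_q^2\le n+O(1).\tag{13}$$
The Poisson kernel at $a(t)$ is $P_t=\prod_qP_{q,t}$, where $P_{q,t}=(1-r_q^2)/|1-\overline{a_q(t)}z_q|^2$.

**Lemma 5.** Let $n$ be large and $L\ge n^{1/3}$. Put $\theta=\frac1{12}6^{-32n/L^2}$ and $A=Cne^{3L}\theta^{-2}$, with $C$ a suitable absolute constant. There are probability densities $\kappa_t(z)$, jointly measurable in $t\in[0,1]$ and $z$, with the following properties.

(i) $\kappa_t\le\theta^{-1}P_t$.

(ii) If $H$ is holomorphic near the closed polydisc, then $H(a(t))=\mathbb E[H\kappa_t]$ and $\log|H(a(t))|\le\mathbb E[\kappa_t\log|H|]$.

(iii) $\int_0^1\mathbb E[\kappa_t\kappa_u]\,du\le A$ for every $t\in[0,1]$.

*Proof.* Let $w$ be uniform on the torus. Let $\Omega$ be the set of $w$ such that, for all $y$,
$$\Big|\sum_{q\le y}r_qw_q\Big|\le L\qquad\text{and}\qquad\Big|\sum_{q\le y}r_q^2w_q^2\Big|\le L.$$
This set is invariant under $w\mapsto e^{i\vartheta}w$.

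*The measure of $\Omega$.* Split the primes into consecutive blocks with $L^2/16\le\sum r_q^2\le L^2/8$, allowing the last block to be smaller. By (13) there are at most $1+32n/L^2$ blocks.

Suppose that the sum $\Sigma$ of the $r_qw_q$ over the earlier blocks satisfies $|\Sigma|\le L/2$. By Kolmogorov's inequality, with probability at least $1/2$ all partial sums within the next block have modulus at most $L/2$. Conditionally on this event, the law of the block sum $\Sigma'$ is rotation invariant. So with conditional probability at least $1/3$ we have $\operatorname{Re}(\Sigma'\overline\Sigma)\le-|\Sigma||\Sigma'|/2$, and then
$$|\Sigma+\Sigma'|^2\le|\Sigma|^2+|\Sigma'|^2-|\Sigma||\Sigma'|\le L^2/4.$$
By induction, the first condition defining $\Omega$ holds with probability at least $6^{-1-32n/L^2}=2\theta$.

Since $\sum r_q^4<1/2$, Hoeffding's maximal inequality for the real and imaginary parts shows that the second condition fails with probability at most $4e^{-L^2/2}$. This is at most $\theta$ for large $n$, because $n/L^2\le L$. Thus $\mathbb P(\Omega)\ge\theta$.

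*The densities.* The map
$$\Theta_t(w)_q=q^{-it}\frac{w_q+r_q}{1+r_qw_q}$$
sends $0$ to $a(t)$ and pushes Haar measure forward to the measure with density $P_t$. Define
$$\kappa_t=P_t\,\mathbf 1_{\Theta_t(\Omega)}/\mathbb P(\Omega).$$
Property (i) is immediate. For (ii), apply the mean value property and Jensen's inequality to the one-variable function $\zeta\mapsto H(\Theta_t(\zeta w))$. Then average over $w\in\Omega$, using the rotation invariance of $\Omega$.

*The overlap.* At $z=\Theta_t(w)$ we have $P_{q,t}=|1+r_qw_q|^2/(1-r_q^2)$. Moreover
$$\log|1+r_qw_q|^2=2\operatorname{Re}(r_qw_q)-\operatorname{Re}(r_q^2w_q^2)+O(r_q^3).$$
Hence $\prod_{q\le y}P_{q,t}\ll e^{3L}\log y$ on $\Theta_t(\Omega)$, for every $y\ge e$.

Given $u\neq t$, choose $\log y=\min(|t-u|^{-1},e^n)$. By independence and $\mathbb EP_{q,u}=1$,
$$\mathbb E[\kappa_t\kappa_u]\ll\theta^{-2}e^{3L}\log y\prod_{q>y}\mathbb E[P_{q,t}P_{q,u}].$$
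Parseval's identity gives
$$\mathbb E[P_{q,t}P_{q,u}]=1+2r_q^2\cos((t-u)\log q)+O(r_q^4).$$
The product is thus $O(1)$, by (13) if $y=y_n$ and by (3) otherwise. Finally, $\int_0^1\min(|t-u|^{-1},e^n)\,du\ll n$, which proves (iii). ∎

### The range $0<p\le4/3$

Put $K=\int_0^1\kappa_u\,du$. By (ii), the concavity of the logarithm, and (iii),
$$\log|F(a(t))|^p\le\mathbb E\Big[\kappa_t\log\frac{|F|^p}{1+K}\Big]+\mathbb E[\kappa_t\log(1+K)]\le\log\mathbb E\Big[\frac{\kappa_t|F|^p}{1+K}\Big]+\log(1+A).$$
Exponentiating and integrating in $t$ gives
$$\int_0^1|F(a(t))|^pdt\le(1+A)\,\mathbb E\Big[\frac{K|F|^p}{1+K}\Big]\le(1+A)\|f\|_p^p.$$
With $L=n^{1/3}$ we have $\log(1+A)\ll n^{1/3}$. This bound is valid for all $p>0$. It proves the upper bounds of Theorem 1 for $p\le4/3$, where $2-p\asymp1$.

### The range $4/3<p<2$

It remains to gain the factor $(2-p)^{2/3}$. The conjugate exponent satisfies $2<p'<4$.

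Partition the primes into the sets $Q_1=\{q\le y_1\}$, $Q_k=\{y_{k-1}<q\le y_k\}$ for $1<k<n$, and $Q_n=\{q>y_{n-1}\}$. By (2) and (13), $\sum_{q\in Q_k}r_q^2\ll1$ for each $k$.

Let $F_k$ be $F$ with the variables in $Q_{k+1},\dots,Q_n$ set to zero, and put $\Delta_k=F_k-F_{k-1}$. Then $F=F(0)+\sum_{k=1}^n\Delta_k$, and $|F(0)|\le\|f\|_p$.

Fix $k$. Let $\kappa_t$ now denote the densities of Lemma 5 for the primes in $Q_{<k}=Q_1\cup\dots\cup Q_{k-1}$, with the same $n$ and $L$. If $k=1$, take $\kappa_t=1$. Put
$$U_t=\kappa_t\prod_{q\in Q_{<k}}\frac{1-\overline{a_q(t)}z_q}{1-r_q^2},\qquad V_t=\prod_{q\in Q_k}\big(1-a_q(t)\overline{z_q}\big)^{-1}-1.$$
Cauchy's formula in the variables of $Q_k,\dots,Q_n$, followed by (ii), gives
$$\Delta_k(a(t))=\mathbb E[FU_tV_t].\tag{14}$$
By (i) and (2),
$$|U_t|^2\le\theta^{-1}\kappa_t\prod_{q\in Q_{<k}}(1-r_q^2)^{-1}\ll\theta^{-1}e^k\kappa_t.\tag{15}$$

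We claim that for $g\in L^2[0,1]$,
$$\Big\|\int_0^1g(t)V_t\,dt\Big\|_4^2\ll e^{-k}\int_0^1|g|^2.\tag{16}$$
Let $\mathcal N$ be the set of integers whose prime factors all lie in $Q_k$, and let $\hat g(u)=\int_0^1g(t)e^{-iut}dt$. The integral on the left equals
$$\sum_{m\in\mathcal N,\,m>1}c_m\overline{z(m)},\qquad c_m=m^{-1/2-\delta}\hat g(\log m).$$
Let $d$ be the divisor function. Apply Cauchy–Schwarz to the coefficients of the square of this series, and use $d(mm')\le d(m)d(m')$. This bounds the left side of (16) by $\sum d(m)|c_m|^2$.

Every $m>1$ in $\mathcal N$ has the form $qm'$ with $q\in Q_k$ and $m'\in\mathcal N$, and then $d(m)\le2d(m')$. Summing first over $q$ and using (2), we get for each integer $i$
$$\sum_{\substack{m\in\mathcal N,\ m>1\\ i\le\log m<i+1}}\frac{d(m)}{m^{1+2\delta}}\ll e^{-k}\sum_{m'\in\mathcal N}\frac{d(m')}{(m')^{1+2\delta}}=e^{-k}\prod_{q\in Q_k}(1-r_q^2)^{-2}\ll e^{-k}.$$
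By Plancherel's theorem,
$$\sum_i\sup_{[i,i+1]}|\hat g|^2\le\int_{\mathbb R}\big(2|\hat g|^2+|\hat g'|^2\big)\ll\int_0^1|g|^2.$$
These two estimates prove (16).

Next consider the operator $\mathcal Kh=\int_0^1h(t)\kappa_t\,dt$. It has norm at most $1$ from $L^1$ to $L^1$. By (iii) and Schur's test, it has norm at most $A^{1/2}$ from $L^2$ to $L^2$. By Riesz–Thorin, its norm from $L^{p'/2}$ to $L^{p'/2}$ is at most $A^{1-2/p'}=A^{2/p-1}$.

Let $b$ be a unit vector in $L^{p'}[0,1]$. Condition on the variables in $Q_{<k}$ and apply (16) to $g(t)=b(t)U_t$. Using $p'<4$ and (15), we obtain
$$\Big\|\int_0^1b(t)U_tV_t\,dt\Big\|_{p'}^2\ll\theta^{-1}\big\|\mathcal K(|b|^2)\big\|_{p'/2}\le\theta^{-1}A^{2/p-1}.$$
By (14) and duality,
$$\|\Delta_k(a(\cdot))\|_{L^p[0,1]}\ll\theta^{-1/2}A^{1/p-1/2}\|f\|_p.$$
Summing over $k$ gives
$$\int_0^1|F(a(t))|^pdt\ll n^p\theta^{-p/2}A^{1-p/2}\|f\|_p^p\le\exp\Big(C\Big(\log n+\frac n{L^2}+(2-p)L\Big)\Big)\|f\|_p^p.$$
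Choose $L=(n/(2-p))^{1/3}\ge n^{1/3}$. For $n\ge n_0(p)$ the exponent is $O((2-p)^{2/3}n^{1/3})$. This completes the proof of Theorem 1. ∎

## 5. Zeros: proof of Theorem 2

In this section constants may depend on $p$, $f$, $I$ and $\phi$.

**Lemma 6.** Let $f\in\mathscr H^p$ be nonzero, and let $0\le\phi\in C_c^\infty(\mathbb R)$. Put $Z_\phi(\delta)=\sum(\beta-\frac12-\delta)_+\,\phi(\gamma)$, summed over the zeros of $f$. Then for $0<\delta\le1$,
$$2\pi Z_\phi(\delta)=\int\phi(t)\log|f(\tfrac12+\delta+it)|\,dt+O(1).$$

*Proof.* Choose $\sigma_0\ge2$ so that $f$ has no zeros in $\sigma\ge\sigma_0$. By (1), $\log^+|f|\ll\log(2/\delta)$ on $\sigma\ge\frac12+\delta$. The Poisson integral of $\log|f|$ over the boundary of that half-plane, evaluated at $\sigma_0$, is at least $\log|f(\sigma_0)|$. The Poisson kernel is bounded below on $\operatorname{supp}\phi$, uniformly in $\delta$. Therefore
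$$\int_{\operatorname{supp}\phi}\big|\log|f(\tfrac12+\delta+it)|\big|\,dt\ll\log(2/\delta).$$
Consequently $\log|f|$ is integrable on $(\frac12,\sigma_0+1)\times\operatorname{supp}\phi$.

Let $\chi$ be smooth, equal to $1$ for $\sigma\le\sigma_0$ and to $0$ for $\sigma\ge\sigma_0+1$. Put
$$\psi(\sigma+it)=(\sigma-\tfrac12-\delta)_+\,\chi(\sigma)\phi(t).$$
Its distributional Laplacian has two parts. One is the measure $\phi(t)\,dt$ on the line $\sigma=\frac12+\delta$. The other is a function supported in the set above and bounded uniformly in $\delta$. Green's formula $\int\log|f|\,\Delta\psi=2\pi\sum\psi(\beta+i\gamma)$ now gives the lemma. ∎

**Proof of (a).** If $|I|=1$, concavity of the logarithm gives
$$T_f(I,\delta)\le p^{-1}\log\big(1+M_p(\delta)\|f\|_p^p\big).$$
By Theorem 1, $T_f(I,\delta)\ll(\log1/\delta)^{1/3}$ for every bounded $I$. Now take $\phi\ge\mathbf 1_I$. Then $B_f(I,2\delta)\le2Z_\phi(\delta)$, and Lemma 6 gives the bound for $B_f$.

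**Proof of (b).** For $n\ge n_0(p)$, let $(f_{n,\tau})$ be the family of Proposition 4 for the interval $[0,1]$. With independent standard complex Gaussians $\xi_{n,\tau}$, put
$$f=\sum_{n\ge n_0}e^{\omega(n)/(2p)}\sum_\tau\xi_{n,\tau}f_{n,\tau}.$$
By (4) and (7), the $n$th term $g_n$ satisfies $\mathbb E_\xi\|g_n\|_p^p\ll e^{-\omega(n)/2}$. Hence $\sum_n\mathbb E_\xi\|g_n\|_p^{\min(1,p)}<\infty$, and the series converges in $\mathscr H^p$ almost surely.

For fixed $s$ with $\sigma>1/2$, the value $f(s)$ is an almost surely convergent sum of independent centred complex Gaussians. It is therefore a centred complex Gaussian, with some finite variance $V(s)$. Put $s_{n,t}=\frac12+e^{-n}+it$. By (6),
$$V(s_{n,t})\gg e^{\omega(n)/p}\qquad(0\le t\le1).$$
Define
$$\varepsilon_n=\int_0^1\Big|\log|f(s_{n,t})|-\tfrac12\log V(s_{n,t})\Big|\,dt.$$
For each $t$ the integrand has the law of $|\log|\xi||$, with $\xi$ a standard complex Gaussian. Thus $\mathbb E_\xi\varepsilon_n^8\ll1$. By Markov's inequality and Borel–Cantelli, almost surely $\varepsilon_n\le n^{1/4}$ for all large $n$.

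Fix a realization $f\in\mathscr H^p$ with this property. It is nonzero. Given $I\subset[0,1]$, choose a smooth nonzero $\phi$ with $0\le\phi\le\mathbf 1_I$. Lemma 6 gives, for large $n$,
$$2\pi Z_\phi(e^{-n})\ge\frac{\omega(n)}{2p}\int\phi-O(n^{1/4})\gg n^{1/3}.$$
Since $Z_\phi$ is monotone, $Z_\phi(\delta)\gg(\log1/\delta)^{1/3}$ for all small $\delta$. Finally,
$$B_f(I,\delta)\ge Z_\phi(\delta),\qquad T_f(I,\delta)\ge2\pi Z_\phi(\delta)-O(1).$$
Together with (a), this proves (b).

**Proof of (c).** For $a>1/3$, convergence follows from (a) by partial summation. Suppose the series converged for some $a\le1/3$ and the function $f$ of part (b). Then it would converge for $a=1/3$. Dominated convergence would give $B_f([0,1],\delta)=o((\log1/\delta)^{1/3})$, contradicting (b). ∎

## 6. Carleson measures: proof of Theorem 3

**Proof of (a).** Enlarge $I$ by a factor at most $e$ so that $|I|=e^{-j}$ for an integer $j\ge0$. Then combine (5), (6) and (7).

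**Proof of (b).** For large $n$, cover the part of the support in the layer $e^{-n-1}<\sigma-\frac12\le e^{-n}$ by adjacent rectangles of height $e^{-n}$. Each has measure
$$\ll e^{-n}\exp\big(-2C_1(2-p)^{2/3}n^{1/3}\big).$$
By subharmonicity, the supremum of $|f|^p$ on such a rectangle is $\ll e^{2n}$ times its area integral over the $e^{-n-2}$-neighbourhood of the rectangle. These neighbourhoods have bounded overlap. The layer therefore contributes
$$\ll\exp\big(-2C_1(2-p)^{2/3}n^{1/3}\big)\sup_{e^{-n-2}\le\delta\le2e^{-n}}M_p(\delta)\,\|f\|_p^p$$
to $\int|f|^pd\mu$. This is summable in $n$ by Theorem 1. The rest of the support is handled by (1). ∎

**Corollary 7.** The composition operator with symbol $\frac32-2^{-s}$ is unbounded on $\mathscr H^p$ for every $0<p<2$.

This is the one-variable linear symbol that the positive results of [3] do not cover.

*Proof.* If the operator were bounded, arc length $\mu$ on the circle $|s-\frac32|=1$ would be a Carleson measure for $\mathscr H^p$. Take $I=[0,e^{-n}]$. The arc starting at $\frac12$ with ordinates in $I$ satisfies $\sigma-\frac12\le e^{-2n}$. Hence $\mu(R(I,n))\ge|I|$, which contradicts Theorem 3(a) for large $n$. ∎
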